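\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate,1]{label=\normalfont(\roman*)}

\newcommand{\VV}{\mathbb{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\opA}{\mathcal{A}}
\newcommand{\ham}{\mathcal{H}}
\newcommand{\ene}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\cc}{\mathrm{CC}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\RPA}{\mathrm{RPA}}
\newcommand{\xx}{\mathrm{x}}
\newcommand{\he}{\hat e}
\newcommand{\hl}{\hat\lambda}
\newcommand{\hD}{\hat\Delta}
\newcommand{\bv}{\bar v}
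\newcommand{\sa}{\mathsf{a}}
\newcommand{\eri}[2]{\langle #1\|#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Coupled-Cluster theory for a metal]{Coupled-Cluster Theory for a Metal:\\ Analysis of the CCSD equations of the electron gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We analyze the Coupled-Cluster equations with singles and doubles (CCSD) for the three-dimensional uniform electron gas, keeping every term and the unscreened Coulomb interaction. We prove that the solution issuing from the Hartree--Fock determinant stays real and non-degenerate at all densities above a threshold which depends neither on the number of electrons nor on the basis. Its energy per electron has a thermodynamic limit, and this limit obeys the Gell-Mann--Brueckner law, including the constant term. In the mean-field regime, the CCSD correlation energy agrees with the exact one in both of its leading terms. The proof shows that the equations generate their own screening and their own gap.
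\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the single-reference Coupled-Cluster (CC) method, truncated at singles and doubles (CCSD), for a system of arbitrarily many electrons. Truncated CC equations need not have a real solution, and their solutions need not approximate an eigenstate. The known existence theorems and error bounds treat one fixed molecule. They do not explain the main practical reason for using the method, which is that it remains accurate as the system grows.

The uniform electron gas is the classical test of this property. As the number of electrons grows, the gap between occupied and virtual orbital energies closes, and the Coulomb interaction is sampled at ever smaller momentum transfers. Perturbation theory diverges from the second order on, however weak the coupling is. Yet the CCSD energy is observed to stay finite \cite{SG,SHS14}. We prove that this is so at high density. Let $r_s$ denote the Wigner--Seitz radius.

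\begin{enumerate}
\item There is an absolute constant $r_0>0$ such that, for every closed shell and every plane-wave cutoff of at least three Fermi momenta, the zero amplitude at $r_s=0$ continues uniquely to a branch of real solutions on $0\le r_s\le r_0$. These solutions are non-degenerate within their symmetry class (Theorem~\ref{thm:main}).
\item Uniformly in the number of electrons, the CCSD correlation energy per electron equals the random-phase energy plus the second-order exchange energy, up to an error which vanishes with $r_s$ (Theorem~\ref{thm:energy}).
\item This energy has a thermodynamic limit. In hartree, and for electrons with spin, the limit is
\begin{equation}\label{eq:GB}
\frac{1-\log 2}{\pi^2}\,\log r_s+c_{\mathrm{GB}}+o(1)\qquad(r_s\to0),
\end{equation}
where $c_{\mathrm{GB}}\approx-0.0469$ is the Gell-Mann--Brueckner constant (Theorem~\ref{thm:TDL}).
\item In the mean-field regime, where the exact ground-state energy is rigorously known to this order, CCSD reproduces both terms of the exact correlation energy (Corollary~\ref{cor:exact}).
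\end{enumerate}

The proof treats two groups of terms without expanding them. The direct ring terms combine into a product, which leads to a scalar nonlinear equation and screens the interaction. The mosaic terms shift the orbital energies, and we show that they open a gap of order $r_s^{3/2}$ times the Fermi energy. The remaining terms diverge logarithmically at the Fermi surface. The gap cuts this divergence off and makes them small.

\subsection{Previous work}

The numerical analysis of the CC method begins with Schneider \cite{Sch} and Rohwedder and Schneider \cite{RS}. They obtained local existence and quasi-optimality from strong monotonicity, assuming a gap and small amplitudes. Hassan, Maday and Wang \cite{HMW} removed the smallness assumption for the untruncated equations, and Hassan and Maday \cite{HM} treated sufficiently fine discretizations under structural hypotheses.

Our starting point is the work of Csirik and Laestadius \cite{CL}. They computed the topological index of CC solutions and used homotopies to prove existence and an energy error bound for truncated equations. Their hypotheses include the smallness of the neglected amplitudes and of certain norms of the fluctuation operator. We ask the same questions about continuation, index and energy, but with constants independent of the size of the system. For periodic insulators, the finite-size error of the method was analyzed by Xing and Lin \cite{XL}. We know of no earlier existence theorem or error bound for a truncated CC method in a gapless system that is uniform in the particle number.

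Formula \eqref{eq:GB} was derived by resumming diagrams \cite{Ma,GB}, and its exchange part was evaluated in \cite{OMS}. Freeman \cite{Fr} and Bishop and L\"uhrmann \cite{BL} obtained the random-phase approximation (RPA) from the ring terms of the CC equations; see \cite{SHS08} for the general equivalence. Lemma~\ref{lem:H}(iii) below is a version of that result. The division of the equations into rings, ladders, crossed rings and mosaics is taken from \cite{SHB}. The idea that the mosaic terms remove the infrared divergences is due to Shepherd, Henderson and Scuseria \cite{SHS14}, who supported it numerically. These works either discard terms or rely on computation.

For the exact ground state, the RPA was justified in the mean-field regime by Benedikter, Nam, Porta, Schlein and Seiringer \cite{BNPSS}, and for the Coulomb potential by Christiansen, Hainzl and Nam \cite{CHN2,CHN3}. See \cite{BLPS} for an upper bound for dense Fermi gases in the thermodynamic limit. From this literature we use one lattice estimate \cite{CHN1}. Corollary~\ref{cor:exact} also uses the main result of \cite{CHN3}.

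\subsection{Outline}

Section~\ref{sec:bg} describes the model and the CCSD equations. Section~\ref{sec:tools} collects the two tools of the analysis: bounds for lattice sums, and a nonlinear equation of Chandrasekhar type. In Section~\ref{sec:ccsd} we rewrite the CCSD equations as a fixed-point problem, solve it, and estimate the energy. The lattice bounds are proved in Appendix~\ref{app:lattice}, and the thermodynamic limit is taken in Appendix~\ref{app:TDL}.

\section{Background}\label{sec:bg}

\subsection{The electron gas}

We consider electrons with $n_s\in\{1,2\}$ spin states in a periodic cube with a neutralizing background. Momenta are measured in units of the Fermi momentum $k_F$, and energies in units of $k_F^2/2$ hartree. The momenta then form a lattice $\eta\ZZ^3$. We assume that $\eta^{-2}$ is a positive integer; every closed shell of more than $n_s$ electrons arises in this way.

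An \emph{orbital label} $q$ consists of a momentum and a spin, the spin being $0$ if $n_s=1$ and $\pm\frac12$ if $n_s=2$. Labels are added and negated componentwise, and $|q|$ is the length of the momentum part. The basis consists of the labels with $|q|\le\Lambda$, where $3\le\Lambda<\infty$. Let $B=\{|q|\le1\}$ and $N=\#B$. The letters $i,j,l,m$ denote labels in $B$, and $a,b,c,d$ denote the other labels of the basis. We write
\[
\int g(q)\,dq:=\eta^3\sum_q g(q),\qquad |X|:=\eta^3\,\#X,
\]
so that $|B|$ is bounded above and below by absolute constants. Integrals over labels have this meaning unless stated otherwise.

The Hamiltonian, without the Madelung constant, is
\[
\ham=\sum_p|p|^2\sa_p^\dag\sa_p+\frac{\eta^3}{2}\sum_{p+q=p'+q'}v(p-p')\,\sa_p^\dag\sa_q^\dag\sa_{q'}\sa_{p'} .
\]
Here $v(k)=\alpha/|k|^2$ if $k$ has nonzero momentum and zero spin, and $v(k)=0$ otherwise. The coupling constant $\alpha=(\pi^2k_F)^{-1}$ is a fixed multiple of $r_s=(9\pi/2n_s)^{1/3}k_F^{-1}$. The \emph{thermodynamic limit} is $\eta\to0$ at fixed $\alpha$.

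The reference $\Phi_0$ is the determinant of the orbitals in $B$. Its energy is denoted by $\ene_\HF$, and the eigenvalues of its mean-field operator are
\[
\varepsilon_p=|p|^2-x(p),\qquad x(p)=\int_Bv(p-i)\,di .
\]

\subsection{Cluster amplitudes and the CCSD equations}

Let $L_k$ be the set of \emph{pairs} $\mu=(a,i)$ with $a-i=k$. We only consider those $k$ for which $L_k\ne\emptyset$, so that $|k|\ge\eta$. An \emph{excitation} is a quadruple with $a+b=i+j$, that is, a point $(\mu,\nu)=((a,i),(b,j))$ of some $L_k\times L_{-k}$. We always write
\[
k=a-i,\qquad k'=a-j,\qquad \iiint:=\int dk\int_{L_k}d\mu\int_{L_{-k}}d\nu .
\]
A function is \emph{even} if it is unchanged when all labels are negated.

Let $\VV$ be the space of real even functions $t^{ab}_{ij}$ of an excitation that are antisymmetric in $a,b$ and in $i,j$. For $t\in\VV$ put $T=\frac{\eta^3}4\sum t^{ab}_{ij}\sa_a^\dag\sa_b^\dag\sa_j\sa_i$. The \emph{CC mapping} $\opA:\VV\to\VV$ is
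\[
\opA(t)^{ab}_{ij}=\eta^{-3}\langle e^{-T}\ham e^T\Phi_0,\sa_a^\dag\sa_b^\dag\sa_j\sa_i\Phi_0\rangle .
\]
Since $\ham$ and $T$ conserve momentum and the spin component, $e^{-T}\ham e^T\Phi_0$ is orthogonal to all singly excited determinants and to all other doubly excited ones. A zero of $\opA$, with vanishing singles, therefore solves the complete set of CCSD equations.

Let $\eri{pq}{p'q'}=v(p-p')-v(p-q')$, and let $P_{ij}g^{ab}_{ij}=g^{ab}_{ij}-g^{ab}_{ji}$, with $P_{ab}$ defined similarly. The standard expression for $\opA$, see e.g.\ \cite[Eq.~(7)]{SHS08}, is
\begin{equation}\label{eq:ccd}
\begin{aligned}
\opA(t)^{ab}_{ij}={}&\eri{ab}{ij}+(\varepsilon_a+\varepsilon_b-\varepsilon_i-\varepsilon_j)t^{ab}_{ij}\\
&+\tfrac12\int\eri{ab}{cd}t^{cd}_{ij}+\tfrac12\int\eri{lm}{ij}t^{ab}_{lm}+\tfrac14\iint\eri{lm}{cd}t^{cd}_{ij}t^{ab}_{lm}\\
&+P_{ij}P_{ab}\int\eri{lb}{cj}t^{ac}_{il}+P_{ij}\iint\eri{lm}{cd}t^{ac}_{il}t^{bd}_{jm}\\
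&-\tfrac12t^{ab}_{ij}\Big(\sum_{c\in\{a,b\}}\iint\eri{lm}{cd}t^{cd}_{lm}+\sum_{l\in\{i,j\}}\iint\eri{lm}{cd}t^{cd}_{lm}\Big).
\end{aligned}
\end{equation}
Each integral runs over the labels left free by the conservation laws. The second line contains the ladder terms, the third the ring and crossed-ring terms, and the fourth the mosaic terms. The CC energy $\ene_\cc=\langle\ham e^T\Phi_0,\Phi_0\rangle$ gives the correlation energy per electron
\begin{equation}\label{eq:ecc}
\ee_\cc(t):=\frac{\ene_\cc-\ene_\HF}{N}=\frac1{2|B|}\iiint v(k)\,t^{ab}_{ij}.
\end{equation}

\subsection{The Gell-Mann--Brueckner energy}\label{sec:GB}

Set
\[
e(q)=\big||q|^2-1-\tfrac12\eta^2\big|\ge\tfrac12\eta^2,\qquad\lambda_\mu=e(a)+e(i)=|a|^2-|i|^2,\qquad\Delta=\lambda_\mu+\lambda_\nu .
\]
With $\Pi_k(y)=2v(k)\int_{L_k}\lambda_\mu(\lambda_\mu^2+y^2)^{-1}d\mu$, the RPA energy and the second-order exchange energy per electron are
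\[
\ee_\RPA=\frac1{2\pi|B|}\int dk\int_0^\infty\big[\log(1+\Pi_k(y))-\Pi_k(y)\big]dy,\qquad
\ee_\xx=\frac1{2|B|}\iiint\frac{v(k)v(k')}{\Delta}.
\]
Let $\ee^\infty_\RPA$ and $\ee^\infty_\xx$ be the same expressions with $\Lambda=\infty$ and with Lebesgue integrals over momenta. The expansion of these explicit integrals is classical \cite{GB,OMS,LG}: for $n_s=2$, the quantity $\frac12k_F^2(\ee^\infty_\RPA+\ee^\infty_\xx)$ equals \eqref{eq:GB}.

In the \emph{mean-field regime} one takes $\alpha=g\eta^2$ with $g>0$ fixed. Let $n_s=1$ and $\kappa=1/\eta$. Then $\kappa^2\ham$ is the Galerkin projection of the Schr\"odinger operator
\[
H_N=-\sum_{n=1}^N\nabla_n^2+\frac1\kappa\sum_{n<n'}V(\mathbf x_n-\mathbf x_{n'}),\qquad V(\mathbf x)=g\sum_{k\in\ZZ^3\setminus\{0\}}\frac{e^{ik\cdot\mathbf x}}{|k|^2},
\]
which acts on antisymmetric functions on the torus of side $2\pi$.

\begin{theorem}[{\cite{CHN2}, \cite[Corollary 1.3]{CHN3}}]\label{thm:CHN}
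For every $g>0$ and $\epsilon>0$, as $\kappa\to\infty$,
\[
\inf\sigma(H_N)=\kappa^2\ene_\HF+\kappa^2N(\ee_\RPA+\ee_\xx)\big|_{\Lambda=\infty}+O(\kappa^{5/6+\epsilon}).
\]
\end{theorem}

The middle term on the right consists of a contribution of order $\kappa\log\kappa$ and one of order $\kappa$.

\section{Lattice sums and the $H$-equation}\label{sec:tools}

From now on $0<\alpha\le\alpha_0$, where $\alpha_0$ is a sufficiently small absolute constant. The letter $C$ denotes constants independent of $\alpha$, $\eta$ and $\Lambda$. We write $X\lesssim Y$ for $X\le C|\log\alpha|^C\,Y$.

\subsection{Lattice sums}

The size of the gap and the small parameter of the analysis are
\[
\gamma=\alpha^{3/2},\qquad\delta=\alpha+\frac{\alpha\eta}{\gamma+\eta^2}\le2\alpha^{1/4}.
\]
Put $\he=e+\gamma$, $\hl=\lambda+2\gamma$ and $\hD=\Delta+4\gamma$. Note that $\alpha\eta\le2\delta\,\he(q)$ for every $q$. With $[k]=\max\{|k|,\eta\}$, define
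\[
\bv(k)=\frac\alpha{[k]^2},\qquad\chi(k)=\frac{[k]}{[k]+\gamma},\qquad u(k)=\frac{\bv(k)}{1+\bv(k)\chi(k)},\qquad n(k)=\min\{1,\bv(k)\}.
\]
The function $u$ plays the role of the screened interaction. Clearly $v\le\bv$, $u\le\bv$ and $u\chi\le n$. For $\mu\in L_k$ let
\[
f_\mu=\frac{\alpha}{1+|k|^2}+\frac{\alpha\eta}{\hl_\mu}\le C\delta .
\]
The symbol $\int_{\mu\ni q}$ denotes the integral over all pairs containing $q$. Under this integral, $k$ is determined by $\mu\in L_k$.

\begin{lemma}\label{lem:lattice}
The following bounds hold for all labels $p,p',q$ and all $E>0$.
\begin{enumerate}
\item We have
\[
|L_k|\le C\min\{|k|,1\},\qquad\int_{L_k}\frac{d\mu}{\lambda_\mu}\le\frac C{1+|k|^2},\qquad\int_{L_k}\frac{d\mu}{\hl_\mu}\le C\chi(k).
\]
If $v(k)\ne0$ and $|k|\le1$, then $|L_k|\ge|k|/C$, and $\lambda_\mu\le3|k|$ on $L_k$.
\item $\displaystyle\int\frac{\bv(p-q)}{e(q)+E}\,dq\le C\alpha\Big(1+\frac\eta E\Big)\log^2\Big(2+\frac1E\Big)$.
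\item $\displaystyle\int\frac{\bv(p-q)}{\he(q)}\,dq\lesssim\delta$ \ and \ $\displaystyle\int\frac{\bv(p-q)\,u(q-p')}{\he(q)}\,dq\lesssim\delta\,u(p-p')$.
\item $|x(q)-2\pi\alpha|\lesssim\delta\,\he(q)$.
\item For $\mu\in L_k$,
\[
\int_{L_{-k}}\frac{\bv(k')}{\hD}\,d\nu\lesssim f_\mu,\qquad\int_{L_k}f_\mu\,d\mu\le C\alpha\,\frac{\min\{|k|,1\}}{1+|k|^2},\qquad\int_{\mu\ni q}v(k)f_\mu\lesssim\alpha^2+\delta^2\he(q).
\]
\item $\displaystyle\int\bv\,n\,dk\le C\gamma$ \ and \ $\displaystyle\int\bv\,n\min\{|k|,1\}\,dk\lesssim\alpha^2$.
\end{enumerate}
\end{lemma}

The proof is given in Appendix~\ref{app:lattice}.

\subsection{The $H$-equation}

Let $L$ be a finite set with a positive measure $d\mu$, let $v\ge0$, and let $\omega$ be a positive function on $L$. We consider the equation
\begin{equation}\label{eq:H}
W_\mu+v\int_L\frac{W_\mu W_\nu}{\omega_\mu+\omega_\nu}\,d\nu=s_\mu\qquad(\mu\in L).
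\end{equation}
For $s=1$, this is a discrete form of the equation for the reciprocal $H$-function of Chandrasekhar \cite{Ch}.

\begin{lemma}\label{lem:H}
\leavevmode
\begin{enumerate}
\item If $s>0$, then \eqref{eq:H} has exactly one positive solution. It depends smoothly on $v$, $\omega$ and $s$.
\item If $W$ and $W^0$ are positive solutions with right-hand sides $s$ and $s^0$, then
\[
\|W-W^0\|_1\le\|s-s^0\|_1,\qquad\Big|\int(W-W^0)-\int(s-s^0)\Big|\le v\,\|W+W^0\|_\infty\|\omega^{-1}\|_1\|s-s^0\|_1 .
\]
\item If $s=1$ and $\Pi(y)=2v\int\omega_\mu(\omega_\mu^2+y^2)^{-1}d\mu$, then
\[
v\int(W_\mu-1)\,d\mu=\frac1\pi\int_0^\infty\big[\log(1+\Pi(y))-\Pi(y)\big]dy .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel $(\omega_\mu+\omega_\nu)^{-1}=\int_0^\infty e^{-y\omega_\mu}e^{-y\omega_\nu}dy$ is positive semidefinite. Hence the functional
\[
\int(W-s\log W)+\frac v2\iint\frac{W_\mu W_\nu}{\omega_\mu+\omega_\nu}
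\]
has a positive definite Hessian on the cone $W>0$. It tends to $+\infty$ at the boundary of the cone and at infinity, and its critical points are the solutions of \eqref{eq:H}. This proves (i).

For (ii), let $\phi=W-W^0$ and $\bar W=\frac12(W+W^0)$. Subtracting the two equations gives
\[
\phi_\mu\Big(1+v\int\frac{\bar W_\nu\,d\nu}{\omega_\mu+\omega_\nu}\Big)=s_\mu-s^0_\mu-v\int\frac{\bar W_\mu\phi_\nu\,d\nu}{\omega_\mu+\omega_\nu}.
\]
Take absolute values and integrate over $\mu$. The two double integrals cancel by symmetry, which gives the first bound. Integrating without absolute values gives the second.

For (iii), let $h$ be multiplication by $\omega$, let $J$ have kernel $1$, and let $Z$ have kernel $-vW_\mu W_\nu/(\omega_\mu+\omega_\nu)$. Then $Z\le0$. The row sums of $-Z$ are $1-W_\mu<1$, so $Z>-1$. Since $(1+Z)1=W$, we have $hZ+Zh+v(1+Z)J(1+Z)=0$. With $A=(1-Z)(1+Z)^{-1}>0$, this identity can be written in the two forms
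\[
AhA=h+2vJ,\qquad h+v(1+Z)J=(1-Z)h(1+Z)^{-1}.
\]
The trace of the second form, combined with the first, gives
\[
\tr h+v\int W=\tr(hA)=\tr\big(h^2+2vh^{1/2}Jh^{1/2}\big)^{1/2}.
\]
Apply the formula $z-z_0=\frac1\pi\int_0^\infty\log\frac{z^2+y^2}{z_0^2+y^2}\,dy$ to the eigenvalues, and evaluate the determinant of the rank-one perturbation. This gives $v\int W=\frac1\pi\int_0^\infty\log(1+\Pi)\,dy$. Finally, $v|L|=\frac1\pi\int_0^\infty\Pi\,dy$.
\end{proof}

The next lemma expresses screening. Its constants do not deteriorate when $v(k)$ is large, and this is what makes small momentum transfers tractable.

\begin{lemma}\label{lem:screen}
Let $L=L_k$ and $v=v(k)$. Suppose that $\hl/C\le\omega\le C\hl$ and $\frac12\le s\le2$. Let $W$ be the positive solution of \eqref{eq:H}, and put $S_{\mu\nu}=vW_\mu W_\nu/(\omega_\mu+\omega_\nu)$.
\begin{enumerate}
\item $C^{-1}\le W_\mu\,(1+v\chi(k))^{1/2}\le C$. In particular, $S_{\mu\nu}\le Cu(k)/(\hl_\mu+\hl_\nu)$.
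\item Suppose that $s_\mu\phi_\mu+\int S_{\mu\nu}\phi_\nu\,d\nu=\rho_\mu$ and $|\rho_\mu|\le A_1+A_2/\hl_\mu$, with constants $A_1,A_2\ge0$. Then $|\phi_\mu|\le C(A_1+A_2/\hl_\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\chi=\chi(k)$ and $G(y)=1+v\int W_\nu(y+\omega_\nu)^{-1}d\nu$, so that $W_\mu=s_\mu/G(\omega_\mu)\le2$. This proves the upper bound in (i) when $v\chi\le1$.

Suppose that $v\chi>1$, so that $|k|^2<\alpha$. Let $\omega_*=\max\omega$. By Lemma~\ref{lem:lattice}(i),
\begin{equation}\label{eq:chi}
\omega_*\le C(|k|+\gamma),\qquad\int\frac1\omega\le C\chi\le C\frac{|L|}{\omega_*}.
\end{equation}
The Cauchy--Schwarz inequality then gives $\int\omega\ge|L|\omega_*/C$. The function $G$ decreases and $yG(y)$ increases. Hence, with $w=1/G(\omega_*)$,
\[
\tfrac12w\,\omega_\mu/\omega_*\le W_\mu\le2w .
\]
It follows that $\int W\ge w|L|/C$, and so $1/w\ge v\int W/(2\omega_*)\ge v\chi w/C$. This is the upper bound. In both cases, the lower bound follows from $G(\omega_\mu)\le1+Cv\chi\max W$.

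For (ii), we first show that $\|\phi\|_\infty\le C\|\rho\|_\infty$. Since $S$ is positive semidefinite, $\|\phi\|_2\le2\|\rho\|_2$. Hence the mean value $\bar\phi$ of $\phi$ satisfies $|\bar\phi|\le2\|\rho\|_\infty$. Let $\beta=|L|\min S_{\mu\nu}\le2$. The kernel $S_{\mu\nu}-\beta/|L|$ is nonnegative and has row sums $s_\mu-W_\mu-\beta$. At a point $\mu$ where $|\phi|$ is maximal, the equation therefore gives
\[
(W_\mu+\beta)\|\phi\|_\infty\le\|\rho\|_\infty+\beta|\bar\phi|\le5\|\rho\|_\infty .
\]
By (i) and \eqref{eq:chi}, we have $W_\mu\ge1/C$ if $v\chi\le1$, and $\beta\ge1/C$ if $v\chi>1$. This proves the claim, and with it the case $A_2=0$.

The operator $s+S$ is symmetric, so $\|\phi\|_1\le C\|\rho\|_1$ by duality. If $A_1=0$, this gives $\|\phi\|_1\le CA_2\chi$. Then
\[
|\phi_\mu|\le2|\rho_\mu|+Cu(k)\|\phi\|_1/\hl_\mu\le CA_2/\hl_\mu,
\]
because $u\chi\le1$. The general case follows by linearity.
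\end{proof}

\section{Analysis of the CCSD equations}\label{sec:ccsd}

\subsection{Definitions and basic properties}

For $t\in\VV$ and $\mu=(a,i)\in L_k$, define
\begin{equation}\label{eq:W}
W_\mu=1+\int_{L_{-k}}t^{ab}_{ij}\,d\nu .
\end{equation}
Given $W$, set
\begin{equation}\label{eq:omega}
F(q)=\int_{\mu\ni q}v(k)(1-W_\mu),\qquad\omega(q)=e(q)\mp(x(q)-2\pi\alpha)+F(q),
\end{equation}
with the upper sign for virtual and the lower sign for occupied $q$. For any function $\omega$ of a label, we write $\omega_\mu=\omega(a)+\omega(i)$ and $D=\omega_\mu+\omega_\nu$. The numbers $\varepsilon_a+F(a)$ and $\varepsilon_i-F(i)$ are the \emph{Brueckner orbital energies}. The gap between the virtual and the occupied ones is
\[
\Gamma=\min_a\omega(a)+\min_i\omega(i).
\]

\begin{lemma}\label{lem:form}
For every $t\in\VV$,
\begin{equation}\label{eq:form}
\opA(t)=P_{ij}\big[v(k)W_\mu W_\nu\big]+Dt+Q(t),
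\end{equation}
where $Q(t)\in\VV$ is given by
\begin{align*}
Q(t)^{ab}_{ij}={}&\int v(a-c)t^{cd}_{ij}\,dc+\int v(l-i)t^{ab}_{lm}\,dl+\tfrac12\iint v(c-l)t^{cd}_{ij}t^{ab}_{lm}\,dc\,dl\\
&-P_{ij}P_{ab}\int v(l-j)t^{ac}_{il}\,dl-P_{ij}\iint v(l-d)t^{ac}_{il}t^{bd}_{jm}\,dl\,dd .
\end{align*}
\end{lemma}

\begin{proof}
In the third line of \eqref{eq:ccd}, the conservation laws give $\eri{lb}{cj}=v(k)-v(l-j)$ and $\eri{lm}{cd}=v(k)-v(l-d)$. The parts containing $v(k)$, together with $\eri{ab}{ij}=P_{ij}v(k)$, add up to
\[
P_{ij}\,v(k)\big[1+(W_\mu-1)+(W_\nu-1)+(W_\mu-1)(W_\nu-1)\big]=P_{ij}\big[v(k)W_\mu W_\nu\big].
\]
The other parts of the third line form the second line of $Q$. By the antisymmetry of $t$, the ladder terms form the first line of $Q$. For the same reason, the mosaic terms equal $(F(a)+F(b)+F(i)+F(j))t^{ab}_{ij}$, and they combine with the Fock eigenvalues to give $Dt$.
\end{proof}

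We call $t\in\VV$ \emph{screened} if $|t^{ab}_{ij}|\le(u(k)+u(k'))/\hD$.

\begin{lemma}\label{lem:Q}
If screened amplitudes, not necessarily equal, are inserted into any of the five terms of $Q$, then its absolute value is $\lesssim\delta\,(u(k)+u(k'))$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:lattice}(iii) repeatedly. Note that $u(b-j)=u(k)$ and $u(b-i)=u(k')$, so that $P_{ij}$ and $P_{ab}$ preserve the desired bound.

The first term is at most
\[
\int\bv(a-c)\,\frac{u(c-i)+u(c-j)}{\he(c)}\,dc\lesssim\delta\,(u(a-i)+u(a-j)).
\]
The second term is treated in the same way. In the third term, the integral over $l$ is $\lesssim\delta(u(c-a)+u(c-b))$, and the integral over $c$ is then of the type just considered, because $u\le\bv$. The integral in the fourth term is at most
\[
\int\bv(l-j)\,\frac{u(k)+u(a-l)}{\he(l)}\,dl\lesssim\delta\,(u(k)+u(k')).
\]
In the fifth term we have $|t^{bd}_{jm}|\le(u(k)+u(d-j))/\he(d)$, so the integral over $d$ is $\lesssim\delta(u(k)+u(l-j))$. The remaining integral runs over $(c,l)\in L_{-k}$, and
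\[
\int_{L_{-k}}\frac{(u(k)+u(a-l))(u(k)+u(l-j))}{\hl_{(c,l)}}\lesssim u(k)^2\chi(k)+\delta u(k)+\delta u(k').
\]
Since $u\chi\le1$, this completes the proof.
\end{proof}

\subsection{A fixed-point formulation}

We write $t=P_{ij}\tau$, where $\tau^{ab}_{ij}=\tau^{ba}_{ji}$ is real and even but need not be antisymmetric. We also treat $\omega$ as an independent even unknown. Let $\KK$ be the compact convex set of all $(\tau,\omega)$ such that
\begin{equation}\label{eq:K}
|\tau^{ab}_{ij}|\le K\,\frac{u(k)}{\hD},\qquad\tfrac12e(q)+c_0\gamma\le\omega(q)\le2e(q)+C_0\gamma .
\end{equation}
The absolute constants $c_0\le\frac12$, $C_0\ge2$ and $K$ are chosen below. On $\KK$ we have $c_0\hD\le D\le C_0\hD$.

The mapping $\Theta(\tau,\omega)=(\tau',\omega')$ is defined in three steps. First, with $t=P_{ij}\tau$, put
\begin{equation}\label{eq:rs}
r=\frac{u(k)}{u(k)+u(k')}\,Q(t),\qquad\sigma_\mu=-\int_{L_{-k}}\tau^{ab}_{ji}\,d\nu,\qquad s_\mu=1+\sigma_\mu-\int_{L_{-k}}\frac rD\,d\nu .
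\end{equation}
Then $P_{ij}r=Q(t)$. Second, on each $L_k$, let $W$ be the positive solution of \eqref{eq:H} with the data $v(k)$, $\omega_\mu$ and $s_\mu$. By uniqueness $W$ is even, so the integral in \eqref{eq:H} may equally be taken over $L_{-k}$. Third, put
\begin{equation}\label{eq:tau}
\tau'=-\frac{v(k)W_\mu W_\nu+r}{D},
\end{equation}
and let $\omega'$ be given by the right-hand side of \eqref{eq:omega} for this $W$. The mapping $\Theta$ is defined and smooth wherever $\omega>0$ and $s>0$.

\begin{lemma}\label{lem:fp}
If $(\tau,\omega)$ is a fixed point of $\Theta$, then $t=P_{ij}\tau$ is a zero of $\opA$, and $W$ and $\omega$ are given by \eqref{eq:W} and \eqref{eq:omega}.
\end{lemma}

\begin{proof}
By \eqref{eq:rs}, \eqref{eq:tau} and \eqref{eq:H},
\[
1+\int t^{ab}_{ij}\,d\nu=1+\sigma_\mu+\int\tau^{ab}_{ij}\,d\nu=s_\mu-v(k)\int\frac{W_\mu W_\nu}D\,d\nu=W_\mu .
\]
Thus \eqref{eq:W} holds, and so does \eqref{eq:omega}. Now apply $P_{ij}$ to $v(k)W_\mu W_\nu+D\tau+r=0$ and use \eqref{eq:form}.
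\end{proof}

The next proposition shows that the equations reproduce the gap which was assumed in \eqref{eq:K}.

\begin{proposition}\label{prop:inv}
The constants $c_0,C_0,K$ and $\alpha_0$ can be chosen so that $\Theta(\KK)\subset\KK$. Moreover, on $\KK$,
\begin{gather}
|r|\lesssim\delta\,u(k),\qquad|\sigma_\mu|\lesssim f_\mu,\qquad|s_\mu-1-\sigma_\mu|\lesssim\delta\,n(k),\label{eq:small}\\
0\le s_\mu-W_\mu\le Cn(k),\qquad|\omega'(q)-e(q)|\lesssim\gamma+\delta\,\he(q).\label{eq:small2}
\end{gather}
\end{proposition}

\begin{proof}
We allow $\alpha_0$ to depend on $c_0$, $C_0$ and $K$. The amplitude $t/K$ is screened, so \eqref{eq:small} follows from Lemma~\ref{lem:Q} and Lemma~\ref{lem:lattice}(i),(v). In particular $|s-1|\lesssim\delta$, so $\frac12\le s\le2$ and $W$ is well defined, with $0<W\le2$.

In the next two paragraphs, no constant $C$ depends on $c_0$, $C_0$ or $K$. Put
\[
p_\mu=s_\mu-W_\mu=v(k)\int\frac{W_\mu W_\nu}D\,d\nu,\qquad F_+(q)=\int_{\mu\ni q}v(k)\,p_\mu .
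\]
Since $D\ge\frac12\lambda_\nu$, Lemma~\ref{lem:lattice}(i) gives $0\le p_\mu\le Cn(k)$. By Lemma~\ref{lem:lattice}(vi), $0\le F_+\le C_1\gamma$ with an absolute constant $C_1$.

We claim that $F_+(q)\ge\gamma/C_2$, with an absolute constant $C_2$, whenever $e(q)\le\gamma$. In this case $\eta^2\le2\gamma$, so $\eta$ is much smaller than $\alpha^{1/2}$. Consider those $k$ of zero spin with $\alpha^{1/2}\le|k|\le2\alpha^{1/2}$ whose momentum makes an angle of at most $\pi/4$ with that of $q$. They form a set of measure at least $\alpha^{3/2}/C$. For each of them, $q$ belongs to a pair in $L_k$, namely $(q,q-k)$ if $q$ is virtual and $(q+k,q)$ if $q$ is occupied. For these $k$ we have $\frac14\le v(k)\le1$. Hence $W\ge\frac12(1+Cv(k))^{-1}\ge1/C$ on $L_k$. Also $|L_k|\ge|k|/C$, and $D\le12|k|+4C_0\gamma\le13|k|$. Therefore $p_\mu\ge1/C$, and the claim follows.

Choose $c_0=\frac12\min\{\frac14,1/C_2\}$ and $C_0=\max\{2,2C_1\}$. Distinguishing the cases $e\le\gamma$ and $e>\gamma$, we find
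\[
\tfrac34e+2c_0\gamma\le e+F_+\le e+\tfrac12C_0\gamma .
\]
On the other hand, \eqref{eq:small} and Lemma~\ref{lem:lattice}(iv)--(vi) give
\[
|\omega'-e-F_+|(q)\le|x(q)-2\pi\alpha|+\int_{\mu\ni q}v(k)|s_\mu-1|\lesssim\alpha^{1/2}\gamma+\delta\,\he(q)\lesssim\alpha^{1/4}\he(q).
\]
Thus $\omega'$ satisfies \eqref{eq:K}, and \eqref{eq:small2} holds.

Finally, Lemma~\ref{lem:screen}(i) gives $v(k)W_\mu W_\nu/D\le C_3u(k)/\hD$, where $C_3$ depends only on $c_0$ and $C_0$. With $K=2C_3$, the bound on $r$ shows that $\tau'$ satisfies \eqref{eq:K}.
\end{proof}

\begin{proposition}\label{prop:contr}
Let $\theta(q)=\gamma+\alpha^{1/8}\he(q)$ and
\[
\|(\tau,\omega)\|=\max\Big\{\alpha^{1/8}\max\frac{\hD|\tau|}{u(k)},\ \max\frac{|\omega|}\theta\Big\}.
\]
In this norm, the derivative of $\Theta$ is bounded by $\frac12$ at every point of $\KK$. Consequently, $\Theta$ has a unique fixed point in $\KK$.
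\end{proposition}

\begin{proof}
Let a dot denote the derivative in a direction with $|\dot\tau|\le\xi u(k)/\hD$ and $|\dot\omega|\le\zeta\theta$. Lemma~\ref{lem:Q}, Lemma~\ref{lem:lattice} and $\delta\le2\alpha^{1/4}$ give
\[
|\dot r|\lesssim\alpha^{1/4}\xi\,u(k),\qquad\frac{|\dot D|}D\le C\zeta\Big(\alpha^{1/8}+\frac\gamma{\hl_\mu}\Big),\qquad|\dot s_\mu|\lesssim\xi f_\mu+\alpha^{1/4}(\xi+\zeta)\,n(k).
\]
Differentiating \eqref{eq:H}, we find that $\phi=\dot W/W$ satisfies
\[
s_\mu\phi_\mu+\int S_{\mu\nu}\phi_\nu\,d\nu=\dot s_\mu+\int S_{\mu\nu}\frac{\dot D}D\,d\nu,\qquad\text{where}\quad\int S_{\mu\nu}\,d\nu\le Cn(k).
\]
For fixed $k$, the resulting bound on the right-hand side has the form $A_1+A_2/\hl_\mu$. Lemma~\ref{lem:screen}(ii) yields
\begin{equation}\label{eq:phi}
|\phi_\mu|\lesssim\xi f_\mu+(\alpha^{1/4}\xi+\alpha^{1/8}\zeta)\,n(k)+\zeta\frac\gamma{\hl_\mu}.
\end{equation}
In particular $|\phi|\lesssim\alpha^{1/4}\xi+\zeta$, and \eqref{eq:tau} gives
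\[
|\dot\tau'|\lesssim(\alpha^{1/4}\xi+\zeta)\,u(k)/\hD .
\]
Next, $\dot\omega'(q)=-\int_{\mu\ni q}v(k)W_\mu\phi_\mu$. We apply parts (v), (vi) and (iii) of Lemma~\ref{lem:lattice} to the three terms of \eqref{eq:phi} and obtain
\[
|\dot\omega'|\lesssim\alpha^{1/2}\xi\,\he+(\alpha^{1/4}\xi+\alpha^{1/8}\zeta)\gamma+\alpha^{1/4}\zeta\gamma\lesssim(\alpha^{1/4}\xi+\alpha^{1/8}\zeta)\,\theta .
\]
Hence $\|(\dot\tau',\dot\omega')\|\lesssim\alpha^{1/8}\max\{\alpha^{1/8}\xi,\zeta\}$, which proves the first statement. Since $\KK$ is convex, $\Theta$ is a contraction of $\KK$.
\end{proof}

\subsection{Continuation of solutions}

As in \cite{CL}, a zero $t$ of $\opA$ is called \emph{non-degenerate} if $\opA'(t):\VV\to\VV$ is invertible. Its \emph{topological index} is then the sign of $\det\opA'(t)$. We write $\opA_\alpha$ to display the coupling constant.

\begin{theorem}[Existence for CCSD, uniformly in the size]\label{thm:main}
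There are absolute constants $\alpha_0>0$ and $C$ such that the following hold for every $n_s$, $\eta$ and $\Lambda$.
\begin{enumerate}
\item There is exactly one continuous curve $[0,\alpha_0]\ni\alpha\mapsto t(\alpha)\in\VV$ with $t(0)=0$ and $\opA_\alpha(t(\alpha))=0$. Each $t(\alpha)$ is non-degenerate and has index $1$.
\item For $\alpha>0$, the amplitudes are screened up to a constant:
\[
|t(\alpha)^{ab}_{ij}|\le C\,\frac{u(a-i)+u(a-j)}{|a|^2+|b|^2-|i|^2-|j|^2+\alpha^{3/2}}.
\]
\item The gap of the Brueckner orbital energies satisfies $\alpha^{3/2}/C\le\Gamma\le C(\alpha^{3/2}+\eta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\alpha>0$, let $(\tau,\omega)$ be the fixed point given by Proposition~\ref{prop:contr}, and let $t(\alpha)=P_{ij}\tau$. This is a zero of $\opA_\alpha$ by Lemma~\ref{lem:fp}. Statements (ii) and (iii) follow from \eqref{eq:K}, because there are both occupied and virtual labels with $e(q)\le C\eta$.

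The set $\KK$ and the mapping $\Theta$ depend continuously on $\alpha>0$. By compactness and uniqueness, so does the fixed point. By (ii), $t(\alpha)\to0$ as $\alpha\to0$ with $\eta$ and $\Lambda$ fixed.

To prove non-degeneracy, fix $y\in\VV$ and replace $Q(t)$ by $Q(t)-\epsilon y$ in \eqref{eq:rs}. The operator $1-\Theta'$ is invertible at the fixed point. The implicit function theorem therefore gives a smooth curve of fixed points $(\tau_\epsilon,\omega_\epsilon)$ of the modified mapping, for small $\epsilon$. The proof of Lemma~\ref{lem:fp} shows that $\opA(P_{ij}\tau_\epsilon)=\epsilon y$. Differentiating at $\epsilon=0$, we see that $y$ lies in the range of $\opA'(t)$. Hence $\opA'(t)$ is surjective, and thus invertible.

At $\alpha=0$, the mapping $\opA_0$ is multiplication by $\Delta>0$. The determinant of $\opA'_\alpha(t(\alpha))$ is continuous and never zero, so it is positive. Finally, consider another continuous curve of zeros starting at $0$. It agrees with ours on a closed set containing $\alpha=0$, and this set is open by the implicit function theorem.
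\end{proof}

\begin{remark}
\leavevmode
\begin{enumerate}
\item The iteration of $\Theta$ converges to the solution at a rate which does not depend on $N$ or on the basis.
\item Non-degeneracy is asserted within $\VV$. We make no claim about variations which break the symmetries imposed on $\VV$.
\item The gap $\Gamma$ belongs to the amplitude equations and is not a spectral gap of $\ham$. It survives the limit $\eta\to0$, in which the gap between the Fock eigenvalues closes. Without it, the integrals in Lemma~\ref{lem:lattice}(iii) would be unbounded in that limit.
\end{enumerate}
\end{remark}

\subsection{An energy estimate}

From now on, $\ee_\cc$ and $\ene_\cc$ are evaluated at the solution of Theorem~\ref{thm:main}.

\begin{theorem}[Energy estimate]\label{thm:energy}
For all $0<\alpha\le\alpha_0$ and all $n_s$, $\eta$ and $\Lambda$,
\[
|\ee_\cc-\ee_\RPA-\ee_\xx|\le C|\log\alpha|^C\,\alpha^2\Big(\alpha+\frac{\alpha\eta}{\alpha^{3/2}+\eta^2}\Big)\le C|\log\alpha|^C\alpha^{9/4}.
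\]
\end{theorem}

\begin{proof}
All quantities are taken at the fixed point. On each $L_k$, let $W^0$ be the positive solution of \eqref{eq:H} with $\lambda$ in place of $\omega$ and with $s=1$. By \eqref{eq:ecc}, \eqref{eq:W} and Lemma~\ref{lem:H}(iii),
\[
2|B|(\ee_\cc-\ee_\RPA)=\int dk\,v(k)\int_{L_k}(W_\mu-W^0_\mu)\,d\mu .
\]
From \eqref{eq:small2} we have $|D-\Delta|\lesssim\gamma+\delta\hD$, and therefore
\begin{equation}\label{eq:DD}
\Big|\frac1\Delta-\frac1D\Big|\lesssim\Big(\delta+\frac\gamma\hD\Big)\frac1\Delta .
\end{equation}
The function $W^0$ also solves \eqref{eq:H} with the weights $\omega_\mu$ and the right-hand side
\[
s^0_\mu=1-v(k)\int W^0_\mu W^0_\nu\Big(\frac1\Delta-\frac1D\Big)d\nu .
\]
We have $v(k)\int W^0_\mu W^0_\nu\Delta^{-1}d\nu=1-W^0_\mu\le Cn(k)$. Thus \eqref{eq:DD} gives $|s^0_\mu-1|\lesssim n(k)(\delta+\gamma/\hl_\mu)$. Together with \eqref{eq:small} and Lemma~\ref{lem:lattice}(i),(v), this yields, on $L_k$,
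\[
\|s-s^0-\sigma\|_1\lesssim n(k)\big(\delta\min\{|k|,1\}+\gamma\big),\qquad\|\sigma\|_1\lesssim\alpha\min\{|k|,1\}.
\]
The two bounds of Lemma~\ref{lem:H}(ii) imply $|\int(W-W^0)-\int(s-s^0)|\le Cn(k)\|s-s^0\|_1$. Since $\alpha\le\delta$, we obtain
\[
\Big|\int_{L_k}(W-W^0-\sigma)\Big|\lesssim n(k)\big(\delta\min\{|k|,1\}+\gamma\big).
\]
Multiply by $v(k)$ and integrate. By Lemma~\ref{lem:lattice}(vi), the result is $\lesssim\delta\alpha^2+\gamma^2\le2\delta\alpha^2$.

It remains to identify the contribution of $\sigma$. Interchanging $i$ and $j$ gives
\[
\int dk\,v(k)\int_{L_k}\sigma_\mu\,d\mu=-\iiint v(k')\,\tau^{ab}_{ij}.
\]
By \eqref{eq:small} and \eqref{eq:small2}, $|W_\mu-1|\lesssim\delta+n(k)$. Hence \eqref{eq:tau} and \eqref{eq:DD} give
\[
\Big|\tau^{ab}_{ij}+\frac{v(k)}\Delta\Big|\lesssim(\delta+n(k))\frac{\bv(k)}\hD+\delta\,\frac{v(k)}{\lambda_\mu}+\frac{\gamma\,v(k)}{\lambda_\mu\,\he(j)}.
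\]
Multiply by $v(k')=v(a-j)$ and integrate over $j$, then over $\mu$, then over $k$. The first term contributes $\lesssim\delta\alpha^2+\alpha^3$, by Lemma~\ref{lem:lattice}(v),(vi). The second contributes $\lesssim\delta\alpha^2$, by Lemma~\ref{lem:lattice}(i) and $\int_Bv(a-j)\,dj\le C\alpha$. The third contributes $\lesssim\gamma\delta\alpha$, by Lemma~\ref{lem:lattice}(i),(iii). So the contribution of $\sigma$ equals $2|B|\ee_\xx$ up to an error $\lesssim\delta\alpha^2$.
\end{proof}

\subsection{The thermodynamic and the mean-field limit}

\begin{theorem}[Thermodynamic limit]\label{thm:TDL}
Fix $n_s$ and $0<\alpha\le\alpha_0$. The limit $\ee^\infty_\cc=\lim\ee_\cc$ exists as $\eta\to0$ and $\Lambda\to\infty$ at any relative rate, and
\[
\tfrac12k_F^2\,\big|\ee^\infty_\cc-\ee^\infty_\RPA-\ee^\infty_\xx\big|\le C\alpha|\log\alpha|^C .
\]
In particular, for $n_s=2$, the CCSD correlation energy per electron in hartree is given by the Gell-Mann--Brueckner formula \eqref{eq:GB}.
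\end{theorem}

The proof is given in Appendix~\ref{app:TDL}. We now compare the CCSD energy with the Schr\"odinger equation itself.

\begin{corollary}[Asymptotic exactness]\label{cor:exact}
Consider the mean-field regime of Section~\ref{sec:GB}, with any $g>0$ and with $\Lambda\ge\kappa^{1/18}$. Then, for every $\epsilon>0$,
\[
\kappa^2\ene_\cc=\inf\sigma(H_N)+O(\kappa^{5/6+\epsilon})\qquad(\kappa\to\infty).
\]
Thus CCSD reproduces both the $\kappa\log\kappa$ term and the $\kappa$ term of the exact correlation energy.
\end{corollary}

\begin{proof}
For large $\kappa$ we have $\alpha\le\alpha_0$ and $\delta\le2g/\kappa$. The error in Theorem~\ref{thm:energy}, multiplied by $\kappa^2N$, is therefore $O(\log^C\kappa)$. The cutoff affects $\ee_\RPA$ and $\ee_\xx$ only through those $k$ with $|k|>\Lambda-1$. For these $k$, both integrands of the $k$-integration are $O(\alpha^2|k|^{-6})$. Removing the cutoff thus changes $\kappa^2N(\ee_\RPA+\ee_\xx)$ by $O(\kappa\Lambda^{-3})=O(\kappa^{5/6})$. Now apply Theorem~\ref{thm:CHN}.
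\end{proof}

\section{Conclusions and further work}

We solved the complete CCSD equations of the electron gas at high density, with bounds that are uniform in the number of electrons and in the basis. The solution is the one connected to the reference determinant, and it has index $1$ (Theorem~\ref{thm:main}). Its energy has a thermodynamic limit with the Gell-Mann--Brueckner expansion (Theorem~\ref{thm:TDL}). No hypothesis on a gap or on the size of the amplitudes was needed, because both are controlled by the equations themselves.

The results have two limitations. The threshold $r_0$ is small and we have not computed it, so metallic densities are not claimed. Also, the comparison with the exact ground state is made only in the mean-field regime; in the thermodynamic limit we compare with the Gell-Mann--Brueckner formula.

It would be interesting to decide whether CCSD also gives the next term of the high-density expansion, of order $r_s\log r_s$. The error in Theorem~\ref{thm:TDL} is of this size, up to powers of the logarithm. Another question is what becomes of the gap $\Gamma$ when triple excitations are included. Their perturbative treatment is known to diverge for metals \cite{SG,MISG}.

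\appendix

\section{Proof of Lemma~\ref{lem:lattice}}\label{app:lattice}

We attach to each lattice point the cube of side $\eta$ centered at it. For $y$ in the cube of $q$, we have $\bv(p-q)\le C\alpha|p-y|^{-2}$. This bounds lattice sums by Lebesgue integrals. We also use the elementary estimate
\begin{equation}\label{eq:shell}
\int_{||y|-1|\le R}\frac{dy}{|p-y|^2}\le CR\log\Big(2+\frac1R\Big)\qquad(0<R\le C),
\end{equation}
in which the integral is a Lebesgue integral. It follows by integrating over spheres.

\emph{Proof of} (i). If $(a,i)\in L_k$, then $1-|k|<|i|\le1$. As $|k|\ge\eta$, this bounds $|L_k|$. For the second bound we use the following estimate from \cite[Appendix~A]{CHN1}: for all $\kappa\ge1$ and $k\in\ZZ^3\setminus\{0\}$,
\[
\sum_{p\in\ZZ^3:\ |p-k|\le\kappa<|p|}\frac1{|p|^2-|p-k|^2}\le C\kappa .
\]
After rescaling, it says that $\int_{L_k}\lambda_\mu^{-1}d\mu\le C$. For $|k|\ge3$ we use $\lambda_\mu\ge|k|^2/3$ instead. The third bound follows from the first two and $\hl\ge2\gamma$.

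Now let $v(k)\ne0$ and $|k|\le1$. Then $\lambda_\mu=2i\cdot k+|k|^2\le3|k|$. The sets $(B+k)\setminus B$ and $B\setminus(B+k)$ both have measure $|L_k|$, so
\[
|k|^2|B|=\int_{B+k}|q|^2dq-\int_B|q|^2dq\le|L_k|\big((1+|k|)^2-(1-|k|)^2\big)=4|k|\,|L_k| .
\]

\emph{Proof of} (ii). In the region $e(q)>2$ we have $e(q)\ge(1+|q|^2)/C$, so this region contributes at most $C\alpha$. For $E'\le4$, the cubes of the points with $e(q)\le E'$ lie within distance $C(E'+\eta)$ of the unit sphere. By \eqref{eq:shell},
\[
\int_{e(q)\le E'}\bv(p-q)\,dq\le C\alpha(E'+\eta)\log(2+1/E').
\]
If $E\ge2$, take $E'=2$. Otherwise, divide by $E'$ and sum over $E'=E,2E,4E,\dots$ up to $4$.

\emph{Proof of} (iii). The first bound is (ii) with $E=\gamma+\frac12\eta^2$. For the second, note that $1/u=[k]^2/\alpha+\chi$ increases with $|k|$, and that it decreases by a factor of at most $4$ when $|k|$ is halved. The ratio $u/\bv=\big(1+\alpha/([k]([k]+\gamma))\big)^{-1}$ also increases with $|k|$.

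If $|q-p'|\ge\frac12|p-p'|$, then $u(q-p')\le4u(p-p')$. Otherwise $\bv(p-q)\le4\bv(p-p')$, and $(u/\bv)(q-p')\le(u/\bv)(p-p')$. In both cases,
\[
\bv(p-q)\,u(q-p')\le4u(p-p')\big(\bv(p-q)+\bv(q-p')\big),
\]
and the first bound applies.

\emph{Proof of} (iv). We compare $x(q)$ with the Lebesgue integral
\[
I(q)=\int_{|y|\le1}\frac{\alpha\,dy}{|q-y|^2}=2\pi\alpha\Big(1+\frac{1-|q|^2}{2|q|}\log\Big|\frac{1+|q|}{1-|q|}\Big|\Big).
\]
The points within distance $\gamma+2\eta$ of $q$ contribute $O(\alpha(\gamma+\eta))$ to both quantities. On each remaining cube, the integrand varies by at most $C\alpha\eta|q-i|^{-3}$, which gives a total error $\lesssim\alpha\eta$. The union of the cubes differs from the unit ball only within distance $C\eta$ of the sphere. By \eqref{eq:shell}, this gives an error $\lesssim\alpha(\eta+\gamma)$. The explicit formula shows that $|I(q)-2\pi\alpha|\lesssim\alpha\he(q)$. Altogether, $|x(q)-2\pi\alpha|\lesssim\alpha(\he(q)+\eta)\le C\delta\he(q)$.

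\emph{Proof of} (v). We have $\hD\ge e(j)+\hl_\mu$. For $|k|\le3$, the first bound is (ii) with $E=\hl_\mu$. For $|k|>3$, use $\hD\ge|k|^2/3$ and $\int_B\bv(a-j)\,dj\le C\alpha$. The second bound follows from (i) and $\eta\le\min\{|k|,1\}$. By (iii), the third integral is $\lesssim\alpha^2+\alpha\eta\delta$, and $\alpha\eta\le2\delta\he(q)$.

\emph{Proof of} (vi). Split the integrals at $|k|=\alpha^{1/2}$ and $|k|=1$, and compare with Lebesgue integrals. \qed

\section{Proof of Theorem~\ref{thm:TDL}}\label{app:TDL}

Throughout this appendix $\alpha$ is fixed, and constants may depend on it.

\emph{Step 1: reduction to finitely many iterations.} Start the iteration of $\Theta$ at $(0,\he)\in\KK$. In the norm of Proposition~\ref{prop:contr}, the diameter of $\KK$ is bounded uniformly in $\eta$ and $\Lambda$. So the $M$th iterate lies within $C2^{-M}$ of the fixed point. For a screened amplitude, Lemma~\ref{lem:lattice}(i),(v) gives
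\begin{equation}\label{eq:dom}
\int_{L_{-k}}|t^{ab}_{ij}|\,d\nu\le Cn(k)+Cf_\mu\le\frac C{1+|k|^2}.
\end{equation}
Hence the energy \eqref{eq:ecc} is a Lipschitz function of $\tau$, uniformly in $\eta$ and $\Lambda$. It therefore suffices to show that the energy of each iterate has a limit.

\emph{Step 2: convergence of the iterates.} Call a label, a pair or an excitation with real momenta \emph{regular} if none of its momenta lies on the unit sphere. We say that a family of lattice functions \emph{converges} if its values have a limit along every sequence of lattice arguments tending to a regular point, and this limit depends only on the point. We show that if $\tau$ and $\omega$ converge, then so do $\tau'$ and $\omega'$.

Consider the integrals defining $Q$, $\sigma$ and $s$ at arguments tending to a regular point, and view them as Lebesgue integrals of step functions. The integrands converge almost everywhere. In each amplitude that occurs, both momentum transfers can be written as the difference between an external label and a label on the other side of the unit sphere. These transfers stay away from zero, so the amplitudes are bounded. By \eqref{eq:K}, they are $O(|c|^{-4})$ when an integration label $c$ tends to infinity. The only singular factor is a single $v$, and it contributes $O(\epsilon)$ from a ball of radius $\epsilon$ about its singularity. Hence the integrals converge. The same is true of $x$.

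Next we treat $W$. Let the lattice vectors $k$ tend to a limit with nonzero momentum. The functions $G$ from the proof of Lemma~\ref{lem:screen} are uniformly bounded and equicontinuous on $[c_0\gamma,\infty)$. Along a subsequence, they converge locally uniformly. Then $W=s/G(\omega)$ converges along this subsequence, and its limit is a bounded positive solution of \eqref{eq:H} with Lebesgue measure. The proof of Lemma~\ref{lem:H}(ii) applies to this measure as well, and shows that there is only one such solution. Thus $W$ converges.

Now $\tau'$ converges by \eqref{eq:tau}. By \eqref{eq:small} and \eqref{eq:small2}, $|1-W_\mu|\le C/(1+|k|^2)$, so $\omega'$ converges by dominated convergence. By induction, every iterate converges. Its energy converges by \eqref{eq:dom} and dominated convergence. This proves that $\ee^\infty_\cc$ exists.

\emph{Step 3: the comparison energies.} For $y>0$, the quantity $\Pi_k(y)$ is a Riemann sum of a continuous function, so it converges. By Lemma~\ref{lem:lattice}(i),
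\[
0\le\Pi_k(y)\le Cv(k)\min\Big\{\frac1{1+|k|^2},\frac{|k|^2}{y^2}\Big\}.
\]
Since $|\log(1+z)-z|\le\min\{z,z^2\}$ for $z\ge0$, dominated convergence gives $\ee_\RPA\to\ee^\infty_\RPA$.

In $\ee_\xx$, replace $\Delta$ by $\Delta+E$ with $E>0$. The resulting sum converges by the argument of Step~2. We have
\[
0\le\frac1\Delta-\frac1{\Delta+E}\le\frac E{\lambda_\mu(e(j)+E)}.
\]
By Lemma~\ref{lem:lattice}(i),(ii), the replacement changes $\ee_\xx$ by at most $C(E+\eta)\log^2(2+1/E)$. Letting $\eta\to0$ and then $E\to0$, we obtain $\ee_\xx\to\ee^\infty_\xx$.

Finally, $\delta\to\alpha$ as $\eta\to0$, and $k_F=(\pi^2\alpha)^{-1}$. The stated bound now follows from Theorem~\ref{thm:energy}. \qed

\end{document}
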